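# Computational Complexity of Sampling-Based Approximation Schemes

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the exponent of $1/\varepsilon$ in the running time of two classical approximation schemes. The maximum cut of a graph on $V$ vertices can be estimated within $\varepsilon V^2$ in time $2^{O(1/\varepsilon^2)}+\mathrm{poly}(V)$, while known lower bounds stop at $2^{(1/\varepsilon)^{1-o(1)}}$. Our first contribution is a lower bound of $2^{(1/\varepsilon)^{2-o(1)}}$. It assumes the Satisfiability Hypothesis, which is unaffected by the recent refutation of the Exponential Time Hypothesis. The same bound holds for Max-Bisection, the cut norm, and the Gale–Berlekamp game.

We then consider Closest String, where the best scheme takes time $I^{O(1/\varepsilon^2)}$ on inputs of size $I$. Under the same hypothesis, no scheme runs in time $2^{\mathrm{poly}(1/\varepsilon)}I^{O(\varepsilon^{-(2-\delta)})}$ for any $\delta>0$. Finally, we prove unconditionally that sum-of-squares needs degree $\Omega(1/\varepsilon^2)$ for dense Max-Cut. This matches the known upper bound up to a constant factor.

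## 1 Introduction

We study how the running time of an approximation scheme must depend on its accuracy. A sample of size $1/\varepsilon^2$ estimates an average within $\varepsilon$, and many schemes try every labeling of such a sample. Their running time is therefore exponential in $1/\varepsilon^2$. Statistical arguments explain the size of the sample, but they do not show that any algorithm has to search through it.

Our first contribution shows that, for dense Max-Cut, no algorithm improves the exponent 2 unless 3SAT on formulas of size $s$ can be solved in time $2^{s^{1-\Omega(1)}}$. In particular, estimating the maximum cut within $cV^{3/2}$, for a small constant $c$, takes time $2^{V^{1-o(1)}}$.

Next we prove the corresponding result for Closest String. There the factor $1/\varepsilon^2$ multiplies the logarithm of the input size in the exponent.

Both results are conditional, so we also ask what can be proved without assumptions. For dense Max-Cut, we determine the required sum-of-squares degree up to a constant factor.

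### 1.1 Motivation: known gaps between upper and lower bounds

Approximation schemes for dense Max-Cut go back to [AKK99, FdlV96, GGR98]. Frieze and Kannan [FK99] achieved the dependence $2^{\widetilde O(1/\varepsilon^2)}$, and Mathieu and Schudy [MS08] achieved $2^{O(1/\varepsilon^2)}$. Yaroslavtsev [Yar14] obtained the latter dependence in sublinear time, and noted a lower bound of $2^{\Omega(\varepsilon^{-1/2})}$ under the Exponential Time Hypothesis (ETH). Hardness of approximation on sparser graphs, as in [FLP16], gives $2^{(1/\varepsilon)^{1-o(1)}}$. We know of no stronger bound for this problem.

Convex relaxations show the same gap. Already $O(1/\varepsilon^2)$ rounds of the Sherali–Adams hierarchy give error $\varepsilon V^2$ [YZ14]. Sparse integrality gaps [Sch08, Tul09] show that sum-of-squares needs degree $\Omega(1/\varepsilon)$.

For Closest String, the scheme of Li, Ma, and Wang [LMW02] was improved in [AIP06] and then, to time $I^{O(1/\vareps^2)}$, by Ma and Sun [MaS09]. Cygan et al. [CLPPS16] ruled out time $f(\varepsilon)I^{o(1/\varepsilon)}$ under ETH, leaving the gap between $1/\varepsilon$ and $1/\varepsilon^2$ open.

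### 1.2 Overview of our results and techniques

Our reduction for Max-Cut resembles a construction of Ferreira Pinto, Palit, and Raskhodnikova [FPR26]. To separate time from query complexity in property testing, they take a small hard instance, pass it through a code, and repeat the result until it fills the input. An approximate answer on the large input then decides the small instance. They mention the exponential running times of [GGR98] as motivation, but do not study approximation schemes or their exponents.

**Dense Max-Cut (Theorem 3.1).** A sparse instance with $m$ constraints occupies a $\Theta(1/m)$ fraction of its adjacency matrix. Repeating it gives hardness only for $\varepsilon\approx1/m$. We insert a code before the repetition, and the code acts on the *solution*. Each symbol is a randomly signed sum of $\Theta(m)$ local terms, so its magnitude is about the square root of the number of satisfied constraints. The objective function adds up these magnitudes. The gap thus becomes $m^{-1/2}$, and only $O(m)$ symbols are needed.

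**Closest String (Theorem 4.1).** Here the objective is the largest symbol. We use an explicit code with $2^b\,\mathrm{poly}(m)$ symbols. A satisfying assignment makes every symbol zero. If the instance is far from satisfiable, every assignment makes some symbol $\Omega(\sqrt{bm})$.

**Sum-of-squares (Theorem 5.1).** The reduction for Max-Cut is not local, because each new variable is the sign of a linear form in all the old ones. Standard transfer arguments for sum-of-squares therefore do not apply. We replace the sign by a trigonometric polynomial. A product of $t$ such functions involves only phases of size $O(\sqrt{tm})$. When $t$ is a small multiple of $m$, its Taylor expansion is accurate enough to preserve positivity.

### 1.3 Related work

**Lower bounds with exponent $1/\varepsilon^2$.** The closest work is by Golowich [Gol26], who obtained this exponent, conditionally, for approximate Nash equilibria and free games. Free games are dense constraint satisfaction problems over alphabets of polynomial size. Our results concern Boolean variables and unweighted graphs. Earlier, Andoni, Indyk, and Pătraşcu [AIP06] proved a conditional bound of $2^{(1/\varepsilon)^{2-o(1)}}$ for Closest Substring.

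**Codes in reductions.** Charikar, Newman, and Nikolov [CNN11] proved hardness of discrepancy by multiplying a sparse set-splitting instance by a Hadamard matrix. Section 4 extends their idea to exponentially many rows. The code in Section 3 is a version of the random embedding of $\ell_2$ into $\ell_1$ [FLM77], and such embeddings have been used for hardness of matrix norms [BGGLT19]. Random blow-ups appear in [AA07]. Pairing each variable with an opposite copy is also standard; see [AN06] and the labeled pairs in [FPR26].

**Sum-of-squares on dense instances.** Ghosh et al. [GJJPR20] proved a degree lower bound of $V^{\delta}$, for a small $\delta>0$, for the Sherrington–Kirkpatrick model. Our instances are not fully random, but the degree is linear in $V$. Jain, Koehler, and Risteski [JKR19] proved that the analysis of correlation rounding is tight. That result limits one rounding method rather than the relaxation.

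### 1.4 Open questions

Our conditional bounds lose $o(1)$ in the exponent, so they do not exclude time $2^{o(1/\varepsilon^2)}$ for Max-Cut. By Theorem 5.1, lowering the sum-of-squares degree cannot give such an algorithm. For Closest String, we allow a leading factor $2^{\mathrm{poly}(1/\varepsilon)}$, and the case of an arbitrary $f(\varepsilon)$ remains open.

**Organization.** Section 2 gives definitions and the sparse instances from which we reduce. Sections 3 and 4 prove the time lower bounds. Section 5 treats sum-of-squares.

## 2 Our model and setup

### 2.1 Problems and notation

A cut of a graph $G$ is a map $\chi$ from its vertices to $\{\pm1\}$. We write $\mathrm{cut}(\chi)$ for the number of edges whose endpoints receive different signs, and $\mathrm{MaxCut}(G)$ for the maximum of this number. For a real matrix $M$, let
$$\|M\|=\max_{x,y}\,y^{\mathsf T}Mx=\max_x\|Mx\|_1,$$
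where $x,y$ range over sign vectors. By bilinearity, allowing entries in $[-1,1]$ does not change the maximum.

The *radius* of a set of strings in $\{\pm1\}^L$ is the smallest radius of a Hamming ball containing the set. Closest String asks for this radius.

Algorithms are randomized and may err with probability $1/3$. We write $S_k$ for a sum of $k$ independent uniform signs.

### 2.2 The hardness assumption

Subexponential algorithms for $k$-SAT were recently announced, refuting ETH [Ope26]. We use the randomized form of a weaker hypothesis of Stearns and Hunt [SH90], which those algorithms leave intact; see [MIT26].

**Assumption 2.1 (Satisfiability Hypothesis).** For every $\delta>0$, no algorithm decides 3SAT on formulas of size $s$ in time $2^{O(s^{1-\delta})}$. Size counts variables plus clauses.

### 2.3 Sum-of-squares

**Definition 2.2.** For even $D$, a *pseudo-expectation of degree $D$* on $\{\pm1\}^n$ is a linear functional $\tilde{\mathbb E}$ on functions of degree at most $D$ such that $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}p^2\ge0$ whenever $\deg p\le D/2$. It *satisfies* a constraint if it vanishes on the indicator that the constraint is violated. We write $\mathrm{SoS}_D(G)$ for the maximum of $\tilde{\mathbb E}\,\mathrm{cut}(\chi)$ over pseudo-expectations of degree $D$.

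The Cauchy–Schwarz inequality holds for $\tilde{\mathbb E}$ on functions of degree at most $D/2$. In particular, $|\tilde{\mathbb E}x^U|\le1$ for every monomial $x^U=\prod_{v\in U}x_v$ with $|U|\le D$.

### 2.4 Hard sparse instances

Fix constants $\Delta\in\mathbb N$ and $\gamma\in(0,1)$. An *instance* consists of $m$ not-all-equal (NAE) clauses on $n$ variables with values in $\{\pm1\}$. Each clause has three literals on distinct variables, and each variable occurs in at least one and at most $\Delta$ clauses. Thus
$$n\le3m\le\Delta n.$$
Let $\mathrm{sat}(x)$ count the clauses satisfied by $x$. This function has degree two. An instance is *far* if $\mathrm{sat}(x)\le(1-\gamma)m$ for all $x$.

The following standard facts hold for suitable $\Delta$ and $\gamma$.

**Fact 2.3 ([Din07, PY91]).** A polynomial-time reduction maps 3CNF formulas of size $s$ to instances with $m\le s\,\mathrm{polylog}\,s$ clauses. Satisfiable formulas give satisfiable instances, and unsatisfiable formulas give far instances.

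To get this form, start with the quasilinear gap version of 3SAT from [Din07]. Add one common new variable to all clauses, making them NAE clauses on four literals. Bound the occurrences by the expander replacement of [PY91]. Finally, use
$$\mathrm{NAE}(a,b,c,d)\iff\exists w:\ \mathrm{NAE}(a,b,w)\wedge\mathrm{NAE}(-w,c,d),\tag{1}$$
and express each equality $a=b$ as $\mathrm{NAE}(a,-b,w)\wedge\mathrm{NAE}(a,-b,-w)$ with a new variable $w$. Each step has linear size and loses a constant factor in the gap.

**Fact 2.4 ([Gri01, Sch08, Tul09]).** There is a constant $\beta>0$ such that, for all large $n_0$, some far instance with $m=\Theta(n_0)$ has a pseudo-expectation of degree $D\ge\beta n$ that satisfies every clause.

To get this form, take $Kn_0$ random parity constraints, each on four of $n_0$ variables, for a large constant $K$. With high probability, every assignment violates a third of them, while a pseudo-expectation of degree $\Omega(n_0)$ satisfies them all [Gri01, Sch08]. Delete the constraints containing a variable with more than a large constant number of occurrences. With probability at least $1/2$, this removes at most a tenth of them. Each remaining constraint is a conjunction of four NAE clauses on four literals, which we split by (1). Every new variable is a function of four old ones, so the degree drops by only a constant factor.

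Asymptotic notation refers to $m\to\infty$. Small instances can be solved by exhaustive search.

## 3 Time lower bound for dense Max-Cut

In this section, we prove the following theorem.

**Theorem 3.1.** Under Assumption 2.1, there is a constant $c>0$ with the following property. For all constants $\theta\in(0,1/2]$ and $\delta>0$, no algorithm estimates the maximum cut of $V$-vertex graphs within $cV^{2-\theta}$ in time $2^{O(V^{2\theta-\delta})}$. In particular, no algorithm achieves error $\varepsilon V^2$ in time $2^{O(\varepsilon^{-(2-\delta)})}\mathrm{poly}(V)$.

The algorithm of [MS08] takes time $2^{O(V^{2\theta})}$ for this task, so the exponent is optimal for every $\theta$.

We construct a code in Section 3.1, repeat it in Section 3.2, and pass to graphs in Section 3.3. Fix an instance and set
$$\eta=\frac{\gamma}{20},\qquad \alpha=\frac2{\sqrt\pi},\qquad R=\left\lceil\frac4{\eta^2}\right\rceil n,\qquad\lambda=\frac{\sqrt m}{\Delta n}\ge\frac1{3\Delta\sqrt m}.$$

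### 3.1 Encoding the solution

For each clause and each of its three pairs $e=(a,b)$ of literals, define the linear form $z_e(x)=(a-b)/2$. On sign vectors, it takes values in $\{0,\pm1\}$. Exactly two of these forms are nonzero in a satisfied clause, and none is nonzero in a violated clause. Hence $z(x)\in\mathbb R^{3m}$ has exactly $2\,\mathrm{sat}(x)$ nonzero entries.

**Definition 3.2.** Let $g$ be an $R\times3m$ matrix of independent uniform signs. Define the $R\times n$ matrix $A$ by $Ax=g\,z(x)$.

A variable occurs in at most $2\Delta$ forms, with coefficients $\pm1/2$. Every entry of $A$ therefore lies in $[-\Delta,\Delta]$.

**Lemma 3.3.** With probability $1-o(1)$, all $x\in\{\pm1\}^n$ satisfy
$$\left|\,\|Ax\|_1-\alpha R\sqrt{\mathrm{sat}(x)}\,\right|\le2\eta R\sqrt m.$$

*Proof.* Fix $x$. Each coordinate of $Ax$ is distributed as $S_{2\,\mathrm{sat}(x)}$. Since $\mathbb E|S_k|=\sqrt{2k/\pi}+O(1)$, the mean of $\|Ax\|_1$ is $\alpha R\sqrt{\mathrm{sat}(x)}+O(R)$.

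The quantity $\|Ax\|_1$ depends on at most $2mR$ entries of $g$, and flipping one of them changes it by at most 2. By McDiarmid's inequality, it deviates from its mean by more than $\eta R\sqrt m$ with probability at most $2e^{-\eta^2R/4}\le2e^{-n}$. A union bound over the $2^n$ assignments finishes the proof. ∎

### 3.2 Repeated instances

Let $N$ be any multiple of $R$ with $N\ge N_0:=36\Delta^2m/\eta^2$. Then
$$2N^{3/2}\le\eta\lambda N^2.\tag{2}$$
Form an $N\times N$ matrix $\bar M$ from $A/\Delta$ by repeating each row $N/R$ times and each column $N/n$ times. Let $M$ have independent entries in $\{\pm1\}$ with $\mathbb E[M\mid A]=\bar M$.

**Lemma 3.4.** With probability $1-o(1)$, the following hold.

1. If the instance is satisfiable, then $\|M\|\ge(\alpha-3\eta)\lambda N^2$.
2. If the instance is far, then $\|M\|\le(\alpha-7\eta)\lambda N^2$.

*Proof.* Averaging a sign vector over repeated rows or columns gives a vector with entries in $[-1,1]$. Therefore
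$$\|\bar M\|=\frac{N^2}{Rn\Delta}\|A\|=\lambda N^2\cdot\frac{\|A\|}{R\sqrt m}.\tag{3}$$
For fixed sign vectors $x,y$, Hoeffding's inequality gives
$$\Pr\left[y^{\mathsf T}(M-\bar M)x>2N^{3/2}\right]\le e^{-2N}.$$
There are $4^N$ such pairs and $4<e^2$. By (2), we get $\|M-\bar M\|\le\eta\lambda N^2$ with probability $1-o(1)$.

Both items now follow from (3) and Lemma 3.3. For the second, use $\alpha\sqrt{1-\gamma}\le\alpha-\gamma/2=\alpha-10\eta$. ∎

### 3.3 Matrices to graphs

**Definition 3.5.** For an $N\times N$ sign matrix $M$, the graph $G_M$ has row vertices $\mathsf r_i^{\pm}$ and column vertices $\mathsf c_k^{\pm}$, for $i,k\in[N]$. The row vertices form a clique, and so do the column vertices. For signs $\rho,\tau$, the vertices $\mathsf r_i^{\rho}$ and $\mathsf c_k^{\tau}$ are adjacent iff $\rho\tau M_{ik}=-1$.

This graph has $V=4N$ vertices and is regular of degree $3N-1$.

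**Lemma 3.6.** Given a cut $\chi$, let $Y$ and $X$ be the sums of $\chi$ over the row and column vertices, respectively. Put
$$y_i=\frac{\chi(\mathsf r_i^+)-\chi(\mathsf r_i^-)}2,\qquad x_k=\frac{\chi(\mathsf c_k^+)-\chi(\mathsf c_k^-)}2.$$
Then
$$\mathrm{cut}(\chi)=3N^2+y^{\mathsf T}Mx-\tfrac14(X^2+XY+Y^2).$$
Consequently, $\mathrm{MaxCut}(G_M)=3N^2+\|M\|$, and a bisection attains this value.

*Proof.* The graph has $6N^2-2N$ edges. The sum of $\chi(u)\chi(v)$ over the edges of the two cliques is $(X^2+Y^2)/2-2N$. Over the remaining edges, it is
$$\sum_{i,k,\rho,\tau}\frac{1-\rho\tau M_{ik}}2\,\chi(\mathsf r_i^\rho)\chi(\mathsf c_k^\tau)=\frac{XY}2-2y^{\mathsf T}Mx.$$
The identity follows from $\mathrm{cut}(\chi)=\frac12\sum_{uv\in E}(1-\chi(u)\chi(v))$.

Since $X^2+XY+Y^2\ge0$, every cut has size at most $3N^2+\|M\|$. For equality, take optimal sign vectors $x,y$ and set $\chi(\mathsf r_i^\pm)=\pm y_i$ and $\chi(\mathsf c_k^\pm)=\pm x_k$. Then $X=Y=0$. ∎

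### 3.4 Proof of Theorem 3.1

Let $c_0=\eta/(12\Delta)$. The two thresholds in Lemma 3.4 differ by
$$4\eta\lambda N^2\ge c_0V^2/\sqrt m.\tag{4}$$
Set $c=c_0/3$, and assume without loss of generality that $\delta<2\theta$.

Given a 3CNF formula of size $s$, apply Fact 2.3. Let $N$ be the least multiple of $R$ that is at least $\max\{N_0,m^{1/(2\theta)}\}$, and build $G_M$ in randomized polynomial time. Then $V=O(m^{1/(2\theta)})$ and $V^{-\theta}\le m^{-1/2}$. By (4) and Lemmas 3.4 and 3.6, an estimate with error $cV^{2-\theta}$ decides the formula.

The forbidden algorithm would compute this estimate in time $2^{O(m^{1-\delta/(2\theta)})}$. Since $m\le s\,\mathrm{polylog}\,s$, this contradicts Assumption 2.1, after standard error reduction. For the last statement of the theorem, take $\theta=1/2$ and $\varepsilon=cV^{-1/2}$. ∎

**Corollary 3.7.** Under Assumption 2.1, for every $\delta>0$, none of the following can be computed in time $2^{O(\varepsilon^{-(2-\delta)})}$ times a polynomial in the input size:

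1. the maximum bisection of a $V$-vertex graph, within $\varepsilon V^2$;
2. the cut norm of an $N\times N$ sign matrix, within $\varepsilon N^2$;
3. the least number of negative entries obtainable from a sign matrix by negating rows and columns (the Gale–Berlekamp game), within a factor $1+\varepsilon$.

*Proof.* The first item follows from Lemma 3.6. The cut norm is the largest absolute sum of a submatrix, and for $\left(\begin{smallmatrix}M&-M\\-M&M\end{smallmatrix}\right)$ it equals $\|M\|$. The value of the Gale–Berlekamp game on $M$ is $(N^2-\|M\|)/2$. ∎

The exponent 2 is achieved for these problems in [FK99, KS09].

## 4 Time lower bound for Closest String

In this section, we use an explicit code whose length is a free parameter.

**Theorem 4.1.** Under Assumption 2.1, for all constants $C$ and $\delta>0$, no algorithm approximates binary Closest String within a factor $1+\varepsilon$ in time $2^{O(\varepsilon^{-C})}\cdot I^{O(\varepsilon^{-(2-\delta)})}$, where $I$ is the input size.

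### 4.1 Construction

Start from an instance. Add a new variable to each clause as a fourth literal. A clause is satisfied iff the new variable can be set so that the four literals sum to zero. Give every variable $v$, old or new, a twin $v'$. There are now $L=2(n+m)\le8m$ variables.

Greedily color the clauses with $3\Delta$ colors so that clauses of the same color share no variable. For each color, form the following linear forms:

- for each clause of that color, the sum of its four literals;
- for each such clause, the same sum with every variable replaced by its twin;
- for each variable $v$ outside these clauses, the form $x_v+x_{v'}$.

Within one color, each of the $L$ variables occurs in exactly one form, with coefficient $\pm1$.

Let $b\in[L]$ and $\omega=\lceil L/b\rceil$. Arrange the forms of a color in an array $(z_{k,l})_{k\in[b],\,l\in[\omega]}$, filling unused positions with zero. Let $\mathcal H\subseteq\{\pm1\}^\omega$ be a four-wise independent family of size $\mathrm{poly}(\omega)$. For each color, each $h\in\mathcal H$, and each $g\in\{\pm1\}^b$, output the string $w\in\{\pm1\}^L$ defined by
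$$\langle w,x\rangle=\sum_{k\le b}g_k\sum_{l\le\omega}h_l\,z_{k,l}(x).$$
The output has size $2^b\,\mathrm{poly}(L)$.

**Lemma 4.2.** If the instance is satisfiable, the radius of these strings is $L/2$. If it is far, the radius is at least $(1+c_1\sqrt{b/L})\,L/2$, for a constant $c_1>0$.

*Proof.* The set of strings is closed under negation. Its radius is therefore
$$\frac L2+\frac12\min_x\max_w|\langle w,x\rangle|.$$

If the instance is satisfiable, extend a satisfying assignment so that all clause sums vanish, and set $x_{v'}=-x_v$. Then every form vanishes.

Suppose the instance is far, and fix $x\in\{\pm1\}^L$. Some color has at least $\gamma m/(3\Delta)$ nonzero forms, each of absolute value at least 2. For that color, let $z_k$ be row $k$ of the array evaluated at $x$, and let $n_k\le\omega$ count its nonzero entries.

For uniform $h\in\mathcal H$, the variable $\langle h,z_k\rangle$ has second moment $\|z_k\|_2^2$ and fourth moment at most $3\|z_k\|_2^4$. Hölder's inequality gives
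$$\mathbb E_h|\langle h,z_k\rangle|\ge\frac{\|z_k\|_2}{\sqrt3}\ge\sqrt{n_k}\ge\frac{n_k}{\sqrt\omega}.$$
For each $h$, we can choose $g$ to match the signs of the inner sums. Hence
$$\max_w|\langle w,x\rangle|\ge\sum_k\mathbb E_h|\langle h,z_k\rangle|\ge\frac{\gamma m}{3\Delta\sqrt\omega}=\Omega(\sqrt{bL}),$$
using $m\ge L/8$ and $\omega\le2L/b$. ∎

### 4.2 Proof of Theorem 4.1

We may assume $C\ge2$ and $\delta<1$. Apply Fact 2.3 and the construction above with $b=\lceil L^{1-1/C}\rceil$. By Lemma 4.2, a $(1+\varepsilon)$-approximation decides the formula for some $\varepsilon=\Theta(L^{-1/(2C)})$.

The construction takes time $2^{O(b)}$, and $\log I=O(b)$. The logarithm of the total running time would be
$$O\!\left(\varepsilon^{-C}+b\,\varepsilon^{-(2-\delta)}\right)=O\!\left(L^{1/2}+L^{1-\delta/(2C)}\right).$$
Since $L\le s\,\mathrm{polylog}\,s$, this contradicts Assumption 2.1. ∎

## 5 Sum-of-squares lower bound for dense Max-Cut

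In this section, we prove our unconditional result.

**Theorem 5.1.** There is a constant $c>0$ such that, for every sufficiently small $\varepsilon>0$, there are a graph $G$ on $V$ vertices and a degree $D'\ge c/\varepsilon^2$ with
$$\mathrm{SoS}_{D'}(G)\ge\mathrm{MaxCut}(G)+\varepsilon V^2.$$
One can take $V=O(1/\varepsilon^2)$, or $V$ arbitrarily large.

We apply the construction of Section 3 to an instance from Fact 2.4. Section 5.1 defines a linear functional on the variables of $A$. Section 5.2 proves that it is almost positive, and Section 5.3 computes its value.

Let $\tilde{\mathbb E}_0$ be the pseudo-expectation from Fact 2.4, of degree $D\ge\beta n$. Extend it to all functions on $\{\pm1\}^n$ by assigning zero to monomials of degree above $D$. Cauchy–Schwarz and Parseval's identity give
$$|\tilde{\mathbb E}_0f|\le\sum_U|\hat f(U)|\le2^{n/2}\|f\|_\infty.\tag{5}$$
Put $r=\lfloor D/4\rfloor\ge\beta n/5$. We will use the following bound, valid for real $\phi$:
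$$\left|e^{i\phi}-\sum_{k<r}\frac{(i\phi)^k}{k!}\right|\le\frac{|\phi|^r}{r!}\le\left(\frac{e|\phi|}r\right)^r.\tag{6}$$

### 5.1 A smooth replacement for the sign

A trigonometric polynomial is a finite linear combination of functions $u\mapsto e^{i\xi u}$ with real frequencies $\xi$.

**Lemma 5.2.** There are trigonometric polynomials $\sigma:\mathbb R\to[-1,1]$ and $\psi:\mathbb R\to\mathbb C$, depending only on $\eta$, such that $|\psi|^2=1-\sigma^2$ and, for a standard Gaussian $Z$,
$$\mathbb E[Z\sigma(Z)]\ge\sqrt{2/\pi}-\eta.$$

*Proof.* Extend the sign function periodically from a long interval centered at zero. Its Fejér means are real trigonometric polynomials bounded by 1, and they converge to it almost everywhere. Since $\mathbb E|Z|=\sqrt{2/\pi}$, dominated convergence gives $\sigma$. The Fejér–Riesz theorem, applied to $1-\sigma^2\ge0$, gives $\psi$. ∎

Let $\Lambda$ bound the absolute values of the frequencies of $\sigma$ and $\psi$. Let $B\ge1$ bound the sum of the absolute values of the coefficients of each. Define the linear forms
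$$u_j(x)=\frac{(Ax)_j}{\sqrt{2m}},\qquad j\in[R].$$

**Definition 5.3.** Given $x$, draw $y\in\{\pm1\}^R$ with independent coordinates of means $\sigma(u_j(x))$. For a function $f$ on $\{\pm1\}^{n+R}$, set
$$\mathcal L(f)=\tilde{\mathbb E}_0\left[\mathbb E_{y\mid x}f(x,y)\right].$$

This functional is linear, and $\mathcal L(1)=1$.

### 5.2 Positivity

**Lemma 5.4.** There is a constant $\kappa>0$ such that the following holds with probability $1-o(1)$ over $g$. Every real multilinear polynomial $p(x,y)$ of degree at most $t=\lfloor\kappa n\rfloor$ satisfies
$$\mathcal L(p^2)\ge-2^{-n}\,\mathbb E_{\mathrm{unif}}[p^2].$$

*Proof.* With probability $1-o(1)$, the spectral norm of $g$ is $O(\sqrt R+\sqrt m)$ [Ver18, Theorem 4.4.5]. Since $\|z(x)\|_2^2\le2m$, there is then a constant $C_1$ such that
$$\sum_ju_j(x)^2\le C_1n\quad\text{for all }x\in\{\pm1\}^n.\tag{7}$$

Write $p=\sum_{U,T}\hat p(U,T)x^Uy^T$ and normalize so that $\sum\hat p(U,T)^2=1$. Fix $x$ and expand $p$ in the products $\prod_{j\in J}(y_j-\sigma(u_j))$. These products are orthogonal, and their second moments are $\prod_{j\in J}|\psi(u_j)|^2$. Thus
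$$\mathbb E_{y\mid x}\,p^2=\sum_{J\subseteq[R]}|q_J(x)|^2,$$
where
$$q_J(x)=\sum_U\sum_{T\supseteq J}\hat p(U,T)\,x^U\prod_{j\in J}\psi(u_j(x))\prod_{j\in T\setminus J}\sigma(u_j(x)).$$

Expand the trigonometric polynomials. Each $q_J$ becomes a linear combination of terms $x^Ue^{i\phi(x)}$, where
$$\phi=\sum_{j\in T}\xi_ju_j,\qquad |U|,|T|\le t,\qquad|\xi_j|\le\Lambda.$$
For $\kappa\le1$, the absolute values of the coefficients sum to at most
$$W:=2^{(n+R)/2}B^n=2^{O(n)}.$$
The constant in this exponent does not depend on $\kappa$.

By (7) and Cauchy–Schwarz, $|\phi(x)|\le\Lambda\sqrt{C_1\kappa}\,n$. Replace every exponential by its Taylor polynomial from (6). For sufficiently small $\kappa$, each replacement has error at most
$$\zeta:=\left(\frac{5e\Lambda\sqrt{C_1\kappa}}\beta\right)^{\beta n/5}\le1.$$
We obtain complex polynomials $\tilde q_J(x)$ with $\|q_J-\tilde q_J\|_\infty\le W\zeta$. Since $\phi$ is linear in $x$, they have degree at most $t+r$, which is at most $D/2$ if $\kappa\le\beta/4$.

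Positivity for the real and imaginary parts gives $\tilde{\mathbb E}_0|\tilde q_J|^2\ge0$. Also $\|q_J\|_\infty\le W$, so $|q_J|^2$ and $|\tilde q_J|^2$ differ pointwise by at most $3W^2\zeta$. Apply (5) and sum over $J$:
$$\mathcal L(p^2)\ge-2^R\cdot2^{n/2}\cdot3W^2\zeta.$$
The factor multiplying $\zeta$ is $2^{O(n)}$, independently of $\kappa$. A sufficiently small constant $\kappa$ therefore makes the right side at least $-2^{-n}$. ∎

### 5.3 The value of the functional

**Lemma 5.5.** With probability $1-o(1)$ over $g$,
$$\mathcal L(y^{\mathsf T}Ax)\ge\left(\alpha-\sqrt2\,\eta-o(1)\right)R\sqrt m.$$

*Proof.* Let $S=S_{2m}/\sqrt{2m}$. We first claim that every real polynomial $Q$ of degree at most $2r$ satisfies
$$\mathbb E_g\,\tilde{\mathbb E}_0\,Q(u_j)=\mathbb E\,Q(S).\tag{8}$$
The moment $\mathbb E S_k^d$ is a polynomial in $k$ of degree at most $d/2$. Hence $\mathbb E_gQ(u_j(x))=H(\mathrm{sat}(x))$ for a polynomial $H$ of degree at most $r$, with $H(m)=\mathbb EQ(S)$.

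Let $v_C$ be the indicator that clause $C$ is violated. We have $\tilde{\mathbb E}_0v_C^2=\tilde{\mathbb E}_0v_C=0$. By Cauchy–Schwarz, $\tilde{\mathbb E}_0[v_Cq]=0$ whenever $\deg q\le D/2$. Now $H(\mathrm{sat}(x))-H(m)$ is the product of $\sum_Cv_C=m-\mathrm{sat}(x)$ and a function of degree at most $2r\le D/2$. This proves (8).

Both $|u_j(x)|$ and $|S|$ are always at most $\sqrt{2m}$. Since $r=\Omega(n)$, inequality (6) gives, for large $n$, a real polynomial $P$ of degree at most $r$ with
$$|P(u)-u\sigma(u)|\le2^{-n}\quad\text{for }|u|\le\sqrt{2m}.$$

The numbers $F_j=\tilde{\mathbb E}_0P(u_j)$ are independent and identically distributed, because $F_j$ depends only on row $j$ of $g$. By (8) and the central limit theorem,
$$\mathbb EF_j=\mathbb E[S\sigma(S)]+o(1)\ge\sqrt{2/\pi}-\eta-o(1).$$
The limit is justified because $|u\sigma(u)|\le|u|$ and $\mathbb ES^2=1$. Cauchy–Schwarz and (8) also give
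$$\mathbb EF_j^2\le\mathbb E_g\tilde{\mathbb E}_0P(u_j)^2=\mathbb EP(S)^2\le1+o(1).$$
By Chebyshev's inequality, the average of the $F_j$ is at least $\sqrt{2/\pi}-\eta-o(1)$ with probability $1-o(1)$.

Finally,
$$\mathcal L(y^{\mathsf T}Ax)=\sqrt{2m}\sum_j\tilde{\mathbb E}_0[u_j\sigma(u_j)],$$
and (5) shows that the $j$th term of the sum differs from $F_j$ by at most $2^{-n/2}$. ∎

### 5.4 Proof of Theorem 5.1

Take an instance from Fact 2.4 with $m=\Theta(1/\varepsilon^2)$ and $m\le(c_0/\varepsilon)^2$. Fix $g$ satisfying the conclusions of Lemmas 3.3, 5.4, and 5.5. Define
$$\tilde{\mathbb E}=(1-2^{-n})\mathcal L+2^{-n}\mathbb E_{\mathrm{unif}}.$$
By Lemma 5.4, this is a pseudo-expectation of degree $D'=2t=\Omega(1/\varepsilon^2)$. By Lemma 5.5,
$$\tilde{\mathbb E}[y^{\mathsf T}Ax]\ge(\alpha-2\eta)R\sqrt m.$$

Construct $M$ as in Section 3.2, for any permitted $N$. Let $x'$ and $y'$ be obtained from $x$ and $y$ by repeating coordinates in the same way as the columns and rows. The scaling in (3) gives
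$$\tilde{\mathbb E}[y'^{\mathsf T}\bar Mx']\ge(\alpha-2\eta)\lambda N^2.$$
The numbers $\tilde{\mathbb E}[y'_ix'_k]$ lie in $[-1,1]$ and do not depend on the rounding of $\bar M$ to $M$. By Hoeffding's inequality and (2), with probability $1-o(1)$,
$$\tilde{\mathbb E}[y'^{\mathsf T}Mx']\ge(\alpha-3\eta)\lambda N^2.$$
The instance is far, so the proof of Lemma 3.4 also gives $\|M\|\le(\alpha-7\eta)\lambda N^2$ with probability $1-o(1)$. Fix $M$ satisfying both inequalities.

Substitute $\chi(\mathsf r_i^\pm)=\pm y'_i$ and $\chi(\mathsf c_k^\pm)=\pm x'_k$. This substitution does not increase degrees, so it defines a pseudo-expectation of degree $D'$ on the cuts of $G_M$. It also makes $X=Y=0$ identically. By Lemma 3.6 and (4),
$$\mathrm{SoS}_{D'}(G_M)-\mathrm{MaxCut}(G_M)\ge4\eta\lambda N^2\ge\frac{c_0V^2}{\sqrt m}\ge\varepsilon V^2.$$
The smallest permitted $N$ is $O(m)=O(1/\varepsilon^2)$, and every larger multiple of $R$ is also permitted. ∎

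## References

- [AA07] N. Ailon, N. Alon. Hardness of fully dense problems. *Inf. Comput.*, 2007.
- [AIP06] A. Andoni, P. Indyk, M. Pătraşcu. On the optimality of the dimensionality reduction method. FOCS 2006.
- [AKK99] S. Arora, D. Karger, M. Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. *JCSS*, 1999.
- [AN06] N. Alon, A. Naor. Approximating the cut-norm via Grothendieck's inequality. *SIAM J. Comput.*, 2006.
- [BGGLT19] V. Bhattiprolu, M. Ghosh, V. Guruswami, E. Lee, M. Tulsiani. Approximability of $p\to q$ matrix norms. SODA 2019.
- [CLPPS16] M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Lower bounds for approximation schemes for Closest String. SWAT 2016.
- [CNN11] M. Charikar, A. Newman, A. Nikolov. Tight hardness results for minimizing discrepancy. SODA 2011.
- [Din07] I. Dinur. The PCP theorem by gap amplification. *JACM*, 2007.
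- [FdlV96] W. Fernandez de la Vega. MAX-CUT has a randomized approximation scheme in dense graphs. *Random Struct. Algorithms*, 1996.
- [FK99] A. Frieze, R. Kannan. Quick approximation to matrices and applications. *Combinatorica*, 1999.
- [FLM77] T. Figiel, J. Lindenstrauss, V. Milman. The dimension of almost spherical sections of convex bodies. *Acta Math.*, 1977.
- [FLP16] D. Fotakis, M. Lampis, V. Paschos. Sub-exponential approximation schemes for CSPs: from dense to almost sparse. STACS 2016.
- [FPR26] R. Ferreira Pinto Jr., D. Palit, S. Raskhodnikova. Computational complexity in property testing. SODA 2026.
- [GGR98] O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. *JACM*, 1998.
- [GJJPR20] M. Ghosh, F. Jeronimo, C. Jones, A. Potechin, G. Rajendran. Sum-of-squares lower bounds for Sherrington–Kirkpatrick via planted affine planes. FOCS 2020.
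- [Gol26] N. Golowich. The fine-grained complexity of approximate Nash equilibrium and free games. arXiv:2609.07136.
- [Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *TCS*, 2001.
- [JKR19] V. Jain, F. Koehler, A. Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding. STOC 2019.
- [KS09] M. Karpinski, W. Schudy. Linear time approximation schemes for the Gale–Berlekamp game and related minimization problems. STOC 2009.
- [LMW02] M. Li, B. Ma, L. Wang. On the closest string and substring problems. *JACM*, 2002.
- [MaS09] B. Ma, X. Sun. More efficient algorithms for closest string and substring problems. *SIAM J. Comput.*, 2009.
- [MIT26] MIT Hardness Group et al. ETH is dead, long live SH. arXiv:2611.02650.
- [MS08] C. Mathieu, W. Schudy. Yet another algorithm for dense max cut: go greedy. SODA 2008.
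- [Ope26] OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026. Announced independently by Anthropic.
- [PY91] C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *JCSS*, 1991.
- [Sch08] G. Schoenebeck. Linear level Lasserre lower bounds for certain k-CSPs. FOCS 2008.
- [SH90] R. Stearns, H. Hunt. Power indices and easier hard problems. *Math. Systems Theory*, 1990.
- [Tul09] M. Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. STOC 2009.
- [Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
- [Yar14] G. Yaroslavtsev. Going for speed: sublinear algorithms for dense r-CSPs. Preprint, 2014.
- [YZ14] Y. Yoshida, Y. Zhou. Approximation schemes via Sherali–Adams hierarchy for dense constraint satisfaction problems and assignment problems. ITCS 2014.
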